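\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\qp}{\operatorname{qp}}
\newcommand{\Err}{\operatorname{Err}}

\begin{document}
\title[Wiener-Wintner along polynomials and primes]{The uniform polynomial Wiener-Wintner theorem along polynomials and primes}
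\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2006, N. Frantzikinakis determined when the polynomially weighted averages of a totally ergodic system tend to zero uniformly in the weight. We solve the same problem for every ergodic system, with the iterates $T^n$ replaced by $T^{Q(n)}$ or $T^{Q(p_n)}$, where $Q$ is any nonconstant integer polynomial and $p_n$ is the $n$-th prime. As a consequence, the Wiener-Wintner theorem holds along these sequences, for all polynomial weights and in $L^p$ for all $p>1$.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,\mathcal{X},\mu,T)$ be a \emph{system}, by which we mean an invertible measure preserving transformation of a standard probability space, and write $e(t)=e^{2\pi it}$. Wiener and Wintner~\cite{WW} showed that for $f\in L^1(\mu)$ there is one set of full measure on which the averages $\frac1N\sum_{n\le N}e(n\alpha)f(T^nx)$ converge for all $\alpha\in\R$. Bourgain~\cite{Bo} showed that $\frac1N\sum_{n\le N}f(T^{Q(n)}x)$ converges a.e.\ when $Q\in\Z[t]$ and $f\in L^p(\mu)$, $p>1$. We study a common extension of the two theorems, the averages
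\begin{equation}\label{E:avg}
\frac1N\sum_{n=1}^N\phi(P(a_n))\cdot f(T^{Q(a_n)}x).
\end{equation}
Here $\phi\colon\T\to\C$ is continuous, $P$ belongs to the space $\R_k[t]$ of real polynomials of degree at most $k$, and either $a_n=n$ or $a_n=p_n$, the $n$-th prime.

\begin{definition}
For $r\ge0$, let $\cE_r(T)$ consist of the measurable functions $g$ such that for a.e.\ $x$ there is $P_x\in\R_r[t]$ with $g(T^nx)=e(P_x(n))$ for all $n\in\Z$. Let
$$\cQ_r(T)=\bigcup_{m\in\N}\cE_r(T^m).$$
\end{definition}
For ergodic $T$ and $r\ge1$, the elements of $\cE_r(T)$ are Abramov's quasi-eigenfunctions of level $r$. If $T$ is totally ergodic, then $\cQ_r(T)=\cE_r(T)$; see \cite{L}. For linear iterates, Lesigne~\cite{L} proved that \eqref{E:avg} converges outside a null set independent of $\phi$ and $P$. Frantzikinakis obtained the following uniform result.

\begin{theorem}[{\bf Frantzikinakis~\cite{F}}]\label{T:F}
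Let $T$ be totally ergodic, $f\in L^1(\mu)$, $k\in\N$, $Q(t)=t$ and $a_n=n$. Then $f\perp\cE_k(T)$ if and only if, for a.e.\ $x$ and every continuous $\phi$, the averages \eqref{E:avg} tend to $0$ uniformly in $P\in\R_k[t]$.
\end{theorem}

He also showed that this statement is false for general ergodic systems. Later work on linear iterates includes the extension to nilsequence weights by Host and Kra~\cite{HK2}, its uniform version by Eisner and Zorin-Kranich~\cite{EZ}, and the quantitative theorems of Becker, Jamneshan and Thiele~\cite{BJT}.

Less is known for sparse iterates. For weights $e(n\alpha)$ and polynomial iterates, Eisner and Krause~\cite{EK} obtained uniformity over certain classes of badly approximable $\alpha$. Mehlhop and S{\l}omian~\cite{MS} proved a.e.\ convergence along integers and primes for each fixed $P$, and left open whether the null set can be chosen independently of $P$. Fornal, Fragkos, Krause, Lacey, Mousavi and Sun~\cite{FFK} recently proved the Wiener-Wintner theorem for $a_n=p_n$ with $P$ and $Q$ linear; see also \cite{BK} for related work on weighted averages. As far as we know, the Wiener-Wintner theorem was open for every nonlinear $Q$, even for the averages of $e(n\alpha)f(T^{n^2}x)$.

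Our main result covers every $P$ and $Q$ and identifies the exact obstruction.

\begin{theorem}\label{T:main}
Let $(X,\mathcal X,\mu,T)$ be an ergodic system, $Q\in\Z[t]$ of degree $d\ge1$, $k\in\N$, and $a_n=n$ or $a_n=p_n$. Let $f\in L^p(\mu)$, where $p>1$; if $a_n=n$ and $d=1$, we allow $p=1$. The following are equivalent.

(i) $f\perp\cQ_{\lfloor k/d\rfloor}(T)$.

(ii) For a.e.\ $x$, the averages \eqref{E:avg} tend to $0$ for all continuous $\phi$ and all $P\in\R_k[t]$.

(iii) For a.e.\ $x$ and all continuous $\phi$,
$$\lim_{N\to\infty}\sup_{P\in\R_k[t]}\Big|\frac1N\sum_{n=1}^N\phi(P(a_n))\cdot f(T^{Q(a_n)}x)\Big|=0.$$
\end{theorem}

\begin{theorem}\label{T:conv}
Let $(X,\mathcal X,\mu,T)$ be any system and $f\in L^p(\mu)$, $p>1$. For a.e.\ $x$, the averages \eqref{E:avg} converge for every $Q\in\Z[t]$, every $P\in\R[t]$ and every continuous $\phi$, both for $a_n=n$ and for $a_n=p_n$.
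\end{theorem}

The condition $p>1$ cannot be dropped, since even the unweighted averages can diverge in $L^1$ along the squares~\cite{BM} and along the primes~\cite{LaV}. The case $d=1$, $a_n=n$ of Theorem~\ref{T:main} follows quickly from Theorem~\ref{T:F} and the Host--Kra structure theorem (Lemma~\ref{L:linear}). The main content is the case $d\ge2$. We do not treat general nilsequence weights.

Section 2 contains the proofs. A key idea in \cite{F} is to bound a long average by an average of short ones, using the triangle inequality. For $d\ge2$ this is not available, because the short pieces of the sequence $Q(n)$ are not translates of one another. We show that such an inequality holds nevertheless, up to a summable error (Proposition~\ref{P:key}). To prove it, we use an inverse theorem to reduce the supremum over $P$ to a short list of phases. We then dominate the error, for the whole list at once, by a trigonometric polynomial with rational frequencies, to which a multi-frequency maximal inequality applies. Section 3 gives two examples.

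\section{Proof of the uniform theorem along polynomials and primes}

Fix $Q$ and $k$, and put $r=\lfloor k/d\rfloor$. Let $\theta=1$ if $a_n=n$, and let $\theta$ be the von Mangoldt function $\Lambda$ if $a_n=p_n$. Let $\omega\ge0$ be smooth, of integral $1$, and compactly supported in $(0,3)$. For a weight $\vartheta\colon\N\to\C$ put
$$M_N^\vartheta f(x)=\sup_{P\in\R_k[t]}\Big|\frac1N\sum_n\omega(n/N)\vartheta(n)e(P(n))f(T^{Q(n)}x)\Big|,\qquad M_N=M_N^\theta .$$
Implied constants and the constants $c,C>0$ may depend on $Q,k,\omega$, and may change from line to line. We write $[N]=\{1,\dots,N\}$, and $\cF_D$ for the set of rationals in $\T$ with denominator at most $D$. For $0<\delta<1/10$, the symbol $\qp(\delta)$ stands for a quantity bounded by $\exp((\log(1/\delta))^{C})$. Note that $\qp(1/\qp(\delta))=\qp(\delta)$.

\subsection{Reductions}
We use the maximal inequality
\begin{equation}\label{E:max}
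\Big\lVert\sup_N\frac1N\sum_{n\le N}|f\circ T^{Q(a_n)}|\Big\rVert_p\lesssim_p\norm f_p\qquad(p>1),
\end{equation}
see \cite{Bo} for the integers and \cite{Wi,Na,Tr} for the primes. For $a_n=n$ and $d=1$ we also have the weak type $(1,1)$ inequality.

\begin{proposition}\label{P:reduction}
To prove $(i)\Rightarrow(iii)$ in Theorem~\ref{T:main}, it is enough to show that $M_Nf\to0$ a.e.\ along the powers of $2$, for every $\omega$ and every $f$ with $|f|\le1$ that satisfies (i). We may assume that $Q(0)=0$ and that the leading coefficient $q_0$ of $Q$ is positive.
\end{proposition}
\begin{proof}
The set $\cQ_r(T)=\cQ_r(T^{-1})$ is a $T$-invariant multiplicative group. This justifies the assumptions on $Q$. It also shows that the span of $\cQ_r(T)$ is dense in $L^p(\mathcal A)$ for $p<\infty$, where $\mathcal A$ is the factor that it generates. Thus (i) says that $\E(f|\mathcal A)=0$, and $f$ is an $L^p$ limit of bounded functions with the same property. By the maximal inequality we may take $f$ bounded. Approximating $\phi$ by trigonometric polynomials, we may take $\phi=e$.

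By the prime number theorem we may replace the average over $a_n$ by the average over $n\le N$ with weight $\theta$, uniformly in $P$. Finally, given $\e>0$, there are finitely many multiples of functions $\omega$, bounded by $1$, such that each $1_{(0,t]}$ with $1\le t\le2$ agrees with one of them outside two intervals of length $\e$. Hence the upper limit in (iii) is $O(\e)$ a.e.
\end{proof}

\begin{lemma}\label{L:linear}
Let $T$ be ergodic, $f$ bounded, $f\perp\cQ_r(T)$ and $W\in\N$. Then
$$U_{W,H}f:=\sup_{R\in\R_r[t]}\big|\E_{u\in[H]}e(R(u))\,f\circ T^{Wu}\big|$$
tends to $0$ in $L^1(\mu)$ as $H\to\infty$.
\end{lemma}
\begin{proof}
For $r=0$ this is the mean ergodic theorem. For $r\ge1$ we may take $W=1$, since $1_{W\Z}$ is a combination of linear phases. The claim holds for functions orthogonal to the Host--Kra factor $\mathcal Z_r$ \cite{EZ}, and $\mathcal Z_r$ is an inverse limit of ergodic nilsystems \cite{HK1}. So it suffices to treat $f'=\E(f|\mathcal Y)$ for a nilfactor $\mathcal Y$.

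Let $m$ be the number of connected components of $\mathcal Y$. On each component $Y$, the map $T^m$ is totally ergodic. If $g\in\cE_r(T^m|_Y)$, then the extensions of $g$ by $1$ and by $-1$ both lie in $\cQ_r(T)$. Hence $f'\circ T^i$ is orthogonal to $g1_Y$ for every $i$. Now apply Theorem~\ref{T:F} to $T^m|_Y$ and $f'\circ T^i$, $0\le i<m$.
\end{proof}

Call a weight \emph{$K$-simple} if it equals $\sum_{\lambda\in\cF_K}c_\lambda e(\lambda n)$ with $\sum|c_\lambda|\le K$. The next lemma replaces the primes by such a weight, in the spirit of \cite{KMTT,FFK}. For $v$ supported on an interval of length $O(N)$, let $\Delta_hv(n)=v(n+h)\overline{v(n)}$ and
$$\norm v_{U^s}^{2^s}=N^{-s-1}\sum_{n,h_1,\dots,h_s}\Delta_{h_1}\cdots\Delta_{h_s}v(n).$$

\begin{lemma}\label{L:weight}
For $0<\delta<1/10$ there is a $\qp(\delta)$-simple weight $\theta_\delta$ with $\E_{n\in[N]}|\theta_\delta(n)|^2\lesssim\log^5(1/\delta)$ for all $N$, such that in every system
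$$\norm{M_N^{\theta-\theta_\delta}f}_1\lesssim\delta\qquad\text{whenever }|f|\le1\text{ and }\delta\ge(\log N)^{-3}.$$
\end{lemma}
\begin{proof}
If $\theta=1$, take $\theta_\delta=1$. Let $\theta=\Lambda$. For $v$ supported on $[3N]$, integer polynomials $Q_1,\dots,Q_m$ of degree at most $d$, and $|f_i|\le1$, we have
\begin{equation}\label{E:PET}
\Big|\frac1N\sum_nv(n)\int\prod_if_i\circ T^{Q_i(n)}\,d\mu\Big|\lesssim_{m}\norm v_{U^s},\qquad s=s(m,d).
\end{equation}
This is Bergelson's PET induction as in \cite[Lemma 3.5]{FHK}, with shifts over the full range so that no error term arises. Indeed, one Cauchy--Schwarz step bounds the square of the left side by $N^{-1}\sum_h$ of expressions of the same form, with weight $\Delta_hv$ and a family of lower type. One then uses $N^{-1}\sum_h\norm{\Delta_hv}_{U^s}\lesssim\norm v_{U^{s+1}}^2$. The induction ends after a bounded number of steps with constant polynomials, where the claim is trivial.

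Expanding $\omega$ in a Fourier series, we see that $M_N^vf(x)$ is bounded by a constant times the $U^{k+1}$ norm of $n\mapsto v(n)f(T^{Q(n)}x)$. Raise this to the power $2^{k+1}$, integrate, and apply \eqref{E:PET} for each choice of the shifts. This gives $\norm{M_N^vf}_1\lesssim\norm v_{U^s}$ for some $s=O(1)$.

Let $\Lambda_Y(n)=\prod_{p<Y}\frac p{p-1}1_{p\nmid n}$. For $2\le Y\le Y_0=\exp((\log N)^{1/10})$ we have
$$\norm{(\Lambda-\Lambda_Y)1_{[3N]}}_{U^s}\lesssim Y^{-c}+(\log N)^{-3}.$$
For $Y=Y_0$ this is due to Leng \cite[Section 5]{Le}, building on \cite{LSS,TT}. The comparison of $\Lambda_Y$ with $\Lambda_{Y_0}$ is in \cite[Section 4]{KMTT}. (On expanding the $2^s$-th power of the norm of $\Lambda_Y-\Lambda_{Y_0}$, the fundamental lemma of the sieve shows that the terms agree up to $O(1/Y)$, and their signs cancel.)

Take $Y=\delta^{-C}$. Obtain $\theta_\delta$ from $\Lambda_Y$ by expanding $\prod_{p<Y}(1-1_{p\mid n})$ and keeping the terms with at most $t=\lfloor\log Y\rfloor$ primes. This weight is $\exp(O(\log^2Y))$-simple. If $m(n)$ is the number of primes below $Y$ that divide $n$, then
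$$|\theta_\delta(n)|\lesssim2^{m(n)}\log Y,\qquad|\theta_\delta(n)-\Lambda_Y(n)|\lesssim\tbinom{m(n)}{t+1}\log Y.$$
The mean of $4^{m(n)}$ on any $[N]$ is $O(\log^3Y)$. The mean of $\binom{m(n)}{t+1}$ is at most $(\sum_{p<Y}1/p)^{t+1}/(t+1)!\lesssim Y^{-2}$. The lemma follows.
\end{proof}

\subsection{Exponential sums}
From now until the end of Section~\ref{S:key} we work on $\Z$. The function $f$ is bounded by $1$ and supported on $[Z]$, where $Z$ is much larger than all scales involved, and $\norm h_q^q=Z^{-1}\sum_x|h(x)|^q$. Lemma~\ref{L:weight} applies, since $f$ can be viewed as a function on a long cycle. Conversely, our $L^1$ bounds for local, translation invariant expressions pass to any system: apply them to $1_{[Z]}(m)f(T^mx)$, integrate, and let $Z\to\infty$. For a kernel $\kappa$ write
$$\kappa\star h(x)=\sum_m\kappa(m)h(x+m),\qquad\widehat\kappa(\xi)=\sum_m\kappa(m)e(m\xi),\qquad\norm\kappa_*=\sum_m|\kappa(m)|.$$

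A polynomial is \emph{$(K,N)$-major} if it is a constant plus $\beta+\sigma$, where $q\beta\in\Z[t]$ for some $q\le K$ and the coefficient of $t^i$ in $\sigma$ has size at most $KN^{-i}$. We take $\beta$ and $\sigma$ to involve only the nonconstant monomials that occur in the polynomial. Weyl's theorem \cite[Proposition 4.3]{GT} says that $|\E_{n\in[N]}e(P(n))|\ge\eta$ forces $P$ to be $(O(\eta^{-C}),N)$-major.

Let $\mathcal V$ be the span of the $t^i$ with $i\le k$ and $d\nmid i$. For each $x\in\Z$, every $P\in\R_k[t]$ can be written uniquely as $R(x+Q(t))+V(t)$, with $R\in\R_r[t]$ and $V\in\mathcal V$. The change of basis is rational and triangular. Hence, for $R$ of any bounded degree and $V\in\mathcal V$,
\begin{equation}\label{E:split}
\begin{gathered}
\text{if }R(x+Q(t))+V(t)\text{ is }(K,N)\text{-major, then}\\
V\text{ is }(O(K),N)\text{-major and }R(x+\cdot)\text{ is }(O(K),N^d)\text{-major.}
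\end{gathered}
\end{equation}
Given a weight $\vartheta$ and a pair $\chi=(R,V)\in\R_r[t]\times\mathcal V$, put
$$\nu_{N,V}(m)=\frac1N\sum_{n:\,Q(n)=m}\omega(n/N)\vartheta(n)e(V(n)),\qquad A_N^\chi f=\nu_{N,V}\star(e(R)f).$$
Then $M_N^\vartheta f=\sup_\chi|A_N^\chi f|$, and the supremum is attained.

Suppose that $V=\beta+\sigma$ is $(K,N)$-major, $\vartheta$ is simple, and $N$ is large. Define $\rho_{N,\sigma}$ on $\R$ by
$$\rho_{N,\sigma}(Q(t))=\frac{\omega(t/N)e(\sigma(t))}{NQ'(t)}\qquad(t/N\in\operatorname{supp}\omega),$$
and by $0$ elsewhere. Then $\rho_N:=\rho_{N,0}=|\rho_{N,\sigma}|$ has integral $1$, is supported in $[0,CN^d]$, and is $O(N^{-d})$. Also $\rho_{N,\sigma}'=O(KN^{-2d})$. Given $D$, put
$$S_\beta(\lambda)=\lim_{N'\to\infty}\E_{n\in[N']}\vartheta(n)e(\beta(n)+\lambda Q(n)),\qquad\tau_\beta(m)=\sum_{\lambda\in\cF_D}S_\beta(\lambda)e(-\lambda m).$$
Finally, let $E_{W,H}h(x)=\E_{u\in[H]}h(x+Wu)$.

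\begin{lemma}\label{L:circle}
Let $\vartheta$ be $K$-simple.

(a) If $W=w!$ and $WH\le N^d/w$, then $\norm{(1-E_{W,H})(\nu_{N,V}\star h)}_2\lesssim K^2w^{-c}\norm h_2$ for every $V\in\mathcal V$.

(b) For each $q\ge2$ there is $c_q>0$ such that, if $K\le D\le N^{c_q}$ and $V=\beta+\sigma\in\mathcal V$ is $(K,N)$-major, then
$$\norm{(\nu_{N,V}-\rho_{N,\sigma}\tau_\beta)\star h}_q\lesssim_qK^2D^{-c_q}\norm h_q.$$
\end{lemma}
\begin{proof}
On $[3N]$ we have $\omega(n/N)=\sum_ic_ie(in/3N)$, with rapidly decreasing $c_i$. Expand $\vartheta$ as well, and apply Weyl's theorem to the coefficient of $t^d$, which is absent from $V$. For every $D\ge1$ this gives
\begin{equation}\label{E:weyl}
|\widehat\nu_{N,V}(\xi)|\lesssim K^2D^{-c}\quad\text{unless }\norm{b\xi}_\T\le DN^{-d}\text{ for some }b\in\N,\ b\le D.
\end{equation}
Take $D=w^{1/2}$. At the exceptional $\xi$, the multiplier of $1-E_{W,H}$ is $O(H\norm{W\xi}_\T)=O(w^{-1/2})$. This proves (a).

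For (b), let $\varphi$ be a Schwartz function with $1_{[-1/2,1/2]}\le\widehat\varphi\le1_{[-1,1]}$. Put $U=N^{d-1/2}$ and
$$\Pi(m)=U^{-1}\varphi(m/U)\sum_{\lambda\in\cF_D}e(-\lambda m).$$
The Ionescu--Wainger theorem for canonical fractions (\cite{KMPWW}; see also \cite[Theorem 1.9]{KMSZ}) states that $h\mapsto\Pi\star h$ has norm $O_{q,\e}(D^\e)$ on $L^{2q}$ for every $\e>0$, provided that $U\ge D^{C_q}$. By \eqref{E:weyl}, the kernel $\nu_{N,V}-\nu_{N,V}*\Pi$ has norm $O(K^2D^{-c})$ on $L^2$. By interpolation it has norm $O(K^2D^{-c_q})$ on $L^q$. Next,
$$\nu_{N,V}*\Pi(m)=\sum_{\lambda\in\cF_D}e(-\lambda m)\sum_nF_m(n)\,\vartheta(n)e(\beta(n)+\lambda Q(n)),$$
where $F_m(t)=(NU)^{-1}\omega(t/N)e(\sigma(t))\varphi((m-Q(t))/U)$. The partial sums of $\vartheta\, e(\beta+\lambda Q)-S_\beta(\lambda)$ are $O(K^3D)$. Moreover,
$$\sum_m\int|F_m'|\lesssim N^{-1/2},\qquad\sum_m\Big|\int F_m-\rho_{N,\sigma}(m)\Big|\lesssim KN^{-1/2}.$$
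Summation by parts gives $\norm{\nu_{N,V}*\Pi-\rho_{N,\sigma}\tau_\beta}_*\lesssim D^CN^{-1/2}$, and (b) follows.
\end{proof}

\subsection{An inverse theorem}
We need three results from higher order Fourier analysis. The terminology for nilmanifolds is that of \cite{Le}, and all degrees are bounded.

\smallskip\noindent{\bf (A)} (Kravitz--Kuca--Leng \cite[Theorem 1.6]{KKL1}, special case.) Fix $\mathbf P_0=0,\mathbf P_1,\dots,\mathbf P_m\in\Z[t]^2$ of degree at most $d$, such that $\mathbf P_m-\mathbf P_i$ has degree $d$ and leading coefficient $(q_0,0)$ for all $i<m$. Let $f_0,\dots,f_m$ be $1$-bounded and supported on $[L]^2$, where $L\asymp N^d$ and $N\ge C\delta^{-C}$. If $|\sum_{\mathbf x}\E_{n\in[N]}\prod_if_i(\mathbf x+\mathbf P_i(n))|\ge\delta L^2$, then for some $s=O(1)$
$$\sum_{\mathbf x}\E_{|h_i|,|h_i'|\le N^d}\Delta_{(q_0(h_1-h_1'),0)}\cdots\Delta_{(q_0(h_s-h_s'),0)}f_m(\mathbf x)\gtrsim\delta^CL^2.$$

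\noindent{\bf (B)} (Leng--Sah--Sawhney \cite{LSS}.) A $1$-bounded function on $[L]$ with $U^s$ norm at least $\delta$ has correlation at least $1/\qp(\delta)$ with a nilsequence $F(g(n)\Gamma)$ of degree $s-1$, dimension at most $(\log(1/\delta))^C$, and complexity and Lipschitz norm $\qp(\delta)$.

\smallskip\noindent{\bf (C)} (Leng \cite[Theorem 4 and Lemma A.1]{Le}.) Let $G/\Gamma$ have step $s$, dimension $m$ and complexity $M\ge10$, and let $N\ge M'=M^{(2m)^C}$. Let $F$ be an $M$-Lipschitz vertical character with nonzero frequency $\xi$ of size at most $M$ on $G_{(s)}$, the last term of the lower central series. If $|\E_{n\in[N]}F(g(n)\Gamma)|\ge1/M$, then there are horizontal characters $\eta_i$ of size at most $M'$, with $\norm{\eta_i\circ g}_{C^\infty[N]}\le M'$, such that $\xi$ vanishes on all commutators $[w_1,\dots,w_s]$ of elements of their common kernel.

Moreover, suppose that $g(0)$ is the identity and that $\eta_i$ are any horizontal characters of size at most $M$ with $\norm{\eta_i\circ g}_{C^\infty[N]}\le M$. Then $g=\e g'\gamma$, where $\e$ is $(M',N)$-smooth, $g'$ is a polynomial sequence in the common kernel, and $\gamma$ is $M'$-rational with $\gamma\Gamma$ of period at most $M'$.

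\smallskip
The next proof uses the dual function device of Peluse and Prendiville~\cite{PP}, and a step reduction of the kind used in \cite{KKL2}.

\begin{proposition}\label{P:inverse}
For $0<\delta<1/10$ there is $K=\qp(\delta)$ with the following property. Let $\vartheta$ be $\delta^{-1}$-simple, $N\ge K$, and $I$ an interval of length $N^d$. Suppose that $B\subset I$, $|B|\ge\delta N^d$, and $|A_N^{\chi_x}f(x)|\ge\delta$ for some pairs $\chi_x=(R_x,V_x)$, $x\in B$. Then there is a pair $\chi=(R,V)$, with $V$ $(K,N)$-major, such that for at least $N^d/K$ points $x\in B$ there is $\zeta_x$ of modulus $1$ with
\begin{equation}\label{E:close}
|A_N^{\chi_x}f(y)-\zeta_xA_N^\chi f(y)|\le\delta/4\qquad\text{whenever }|y-x|\le N^d.
\end{equation}
\end{proposition}
\begin{proof}
We write $K$ for various quantities $\qp(\delta)$. Expand $\vartheta$ and $\omega$ as in Lemma~\ref{L:circle}, and pass to a subset of $B$ of size at least $N^d/K$. We may then assume that
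$$|\E_{n\in[3N]}e(P_x(n))f(x+Q(n))|\ge1/K\qquad(x\in B),$$
where $P_x(t)-R_x(x+Q(t))-V_x(t)$ is linear and $(K,N)$-major. After a translation, $I$ and all the points $x+Q(n)$ lie in $[L]$, with $L\asymp N^d$.

{\bf First step.} For a suitable $b$, of modulus $1$ on $B$ and zero elsewhere, the $1$-bounded function
$$\Phi(y)=\E_{n\in[3N]}b(y-Q(n))e(P_{y-Q(n)}(n))$$
satisfies $\sum\Phi f\ge L/K$. Hence $\sum|\Phi|^2\ge L/K$. For every function $h$ we have
\begin{equation}\label{E:dual}
\sum_y\Phi(y)h(y)=\sum_xb(x)\E_{n\in[3N]}e(P_x(n))h(x+Q(n)).
\end{equation}
We take $h=\overline\Phi$, and claim that $\norm\Phi_{U^s}\ge1/K$ on $[L]$ for some $s=O(1)$. If $d=1$, then $\Phi$ correlates with a polynomial phase on a progression of length $\asymp L$, and the claim is clear.

Let $d\ge2$. Since $i!\,n^i=\sum_{l=0}^i(-1)^{i-l}\binom il(z+ln)^i$, there are polynomials $P_{x,l}$ with $P_x(n)=\sum_{l=0}^kP_{x,l}(z+ln)$ for all $z$ and $n$. Summing \eqref{E:dual} over $z\in[L]$ therefore gives a count of the configuration
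$$(x,z),\ (x,z+n),\ \dots,\ (x,z+kn),\ (x+Q(n),z),$$
with $\overline{\Phi}\otimes1_{[L]}$ at the last point. By (A), an average of $\Delta_{h_1}\cdots\Delta_{h_s}\Phi$ is large, where each $h_i$ has a Fej\'er weight on $q_0\Z$; we may assume $s\ge2$. These weights have Fourier transforms with $L^1$ norm $O(1/L)$. Expanding them and using the Gowers--Cauchy--Schwarz inequality proves the claim. By (B),
\begin{equation}\label{E:corr}
\Big|\sum_y\Phi(y)F(g(y)\Gamma)\Big|\ge L/K
\end{equation}
for a nilsequence of bounded degree, dimension $(\log(1/\delta))^{O(1)}$, and complexity and Lipschitz norm at most $K$.

{\bf Second step.} Suppose that $G$ has step $s\ge2$. We show that \eqref{E:corr} also holds with a group of smaller step and bounds of the same form. We may assume that $g(0)$ is the identity. By Fourier expansion along $G_{(s)}$, we may assume that $F$ is a vertical character with frequency $\xi$ of size at most $K$. If $\xi=0$, we pass to $G/G_{(s)}$. Otherwise, by \eqref{E:dual} there is $x\in B$ with
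$$|\E_{n\in[3N]}F(g(x+Q(n))\Gamma)e(P_x(n))|\ge1/K.$$
The sequence $(g(x+Q(n)),P_x(n))$ is polynomial in the $s$-step group $G\times\R$, for the filtration $G_{\lceil i/d\rceil}\times\R$ truncated at a bounded degree. By (C), there are horizontal characters $\eta_i$ of $G$ and integers $b_i$, of size at most $K$, such that each $\eta_i(g(x+Q(t)))+b_iP_x(t)$ is $(K,N)$-major, and $\xi$ vanishes on the commutators of length $s$ in the common kernel $\widetilde G$ of the $(\eta_i,b_i)$.

If all $b_i$ vanish, put $\eta_i'=\eta_i$. If, say, $b_1\ne0$, put $\eta_i'=b_1\eta_i-b_i\eta_1$. In both cases the common kernel $G'$ of the $\eta'_i$ is the projection of $\widetilde G$ to $G$. Since $\R$ is central and $s\ge2$, it follows that $\xi$ vanishes on $G'_{(s)}$. The polynomial $P_x$ has been eliminated, so $\eta_i'(g(x+Q(t)))$ is $(K,N)$-major. By \eqref{E:split} and $|x|\le L$, the polynomial $\eta_i'\circ g$ is $(K,L)$-major. After multiplying $\eta'_i$ by a positive integer at most $K$, we have $\norm{\eta_i'\circ g}_{C^\infty[L]}\le K$.

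Factorize $g=\e g'\gamma$ by (C). Split $[L]$ into at most $K$ progressions on each of which $\gamma\Gamma=\gamma_0\Gamma$ is constant and $\e$ is almost a constant $\e_0$, with $\gamma_0$ and $\e_0$ of size at most $K$. On one of them, $\Phi$ correlates with
$$F(\e_0\gamma_0\cdot\gamma_0^{-1}g'(y)\gamma_0\Gamma).$$
The subgroup $G'$ is normal and $K$-rational, and $F(\e_0\gamma_0\,\cdot)$ is invariant under $G'_{(s)}$. So this is a nilsequence on $G'/G'_{(s)}$, with complexity and Lipschitz norm at most $K$ by \cite[Appendix B]{Le}. Finally, approximate the indicator of the progression in $L^1[L]$ by a trigonometric polynomial whose coefficients have absolute sum at most $K$. This replaces the indicator by a linear phase, which we absorb in the nilsequence.

{\bf Third step.} After $O(1)$ repetitions $G$ is abelian. A last Fourier expansion gives \eqref{E:corr} with $e(R_0(y))$ in place of the nilsequence, where $R_0$ has bounded degree. By \eqref{E:dual} and Weyl's theorem, $P_x(t)+R_0(x+Q(t))$ is $(K,N)$-major for at least $N^d/K$ points $x\in B$. For these $x$, by \eqref{E:split}, $V_x$ is $(K,N)$-major and $R_x+R_0$ is $(K,L)$-major.

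We can therefore divide these points into at most $K$ classes such that, for $i\ge1$ and within each class, the $i$-th coefficients of the $V_x$ agree modulo $1$ up to $c\delta^2N^{-i}$, and those of the $R_x$ agree modulo $1$ up to $c\delta^2L^{-i}$. Any $\chi=\chi_{x_0}$ from the largest class satisfies \eqref{E:close}.
\end{proof}

\begin{corollary}\label{C:single}
(a) Let $\vartheta,N,I,K$ be as in Proposition~\ref{P:inverse}. There is a list $\cL_I$ of at most $K$ pairs $(R,V)$, with $V$ $(K,N)$-major, such that $M_N^\vartheta f\le\delta+\max_{\chi\in\cL_I}|A_N^\chi f|$ at all but $\delta N^d$ points of $I$.

(b) Let $10<w\le\log N$, $W=w!$ and $WH\le N^d/w$. Let $\vartheta=\theta$, or $\vartheta=\theta_\delta$ with $(\log N)^{-3}\le\delta\le1/w$. Then
$$\Big\lVert\sup_\chi|(1-E_{W,H})A_N^\chi f|\Big\rVert_1\lesssim\exp(-(\log w)^c).$$
\end{corollary}
\begin{proof}
For (a), let $\chi_x$ attain the supremum at $x$. Apply Proposition~\ref{P:inverse} repeatedly to the set of points where the inequality still fails.

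For (b), we may assume that $w$ is large. Let $\e=\exp(-(\log w)^c)$ with $c$ small. By Lemma~\ref{L:weight}, at a cost $O(\e)$ we may take $\vartheta=\theta_\e$, which is $K_0$-simple with $K_0=\qp(\e)$. The supremum is then $O(K_0)$. So it suffices to show that, in each interval $I$ of length $N^d$, it exceeds $\e$ on a set of density less than $\e/K_0$.

Suppose not, and choose $\chi_x$ attaining the supremum. By the pigeonhole principle there is $u\in\{0,\dots,H\}$ such that $|A_N^{\chi_x}f(x+Wu)|\ge\e/4$ for at least $N^d/\qp(\e)$ points $x$ of this set. Apply Proposition~\ref{P:inverse} on $I+Wu$. By \eqref{E:close}, there is one pair $\chi$ with $|(1-E_{W,H})A_N^\chi f|\ge\e/2$ at $N^d/\qp(\e)$ points of $I$. Now apply Lemma~\ref{L:circle}(a), with $e(R)f$ restricted to an $O(N^d)$-neighborhood of $I$. It gives $w\le\qp(\e)$, which is false if $c$ is small enough.
\end{proof}

\subsection{From long averages to short ones}\label{S:key}
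The following lemma is a version, for finitely many scales, of Bourgain's multi-frequency maximal inequality~\cite{Bo}.

\begin{lemma}\label{L:RM}
Let $\Theta(y,z)=\sum_{\lambda\in\cF_{D'}}g_\lambda(y)e(\lambda z)$ be nonnegative on $\Z^2$, with each $g_\lambda$ finitely supported. If $2D'^2<U_1<\dots<U_m$ and $m\ge2$, then
$$\sum_x\max_i\Big(\frac1{U_i}\sum_{|y-x|\le U_i/2}\Theta(y,x)\Big)^2\lesssim(\log m)^2\sum_{y,\lambda}|g_\lambda(y)|^2.$$
\end{lemma}
\begin{proof}
Let $\kappa_i\ge0$ be the Fej\'er kernel with $\widehat\kappa_i(\xi)=(1-U_i\norm\xi_\T)_+$. Since $\Theta\ge0$, the $i$-th average is at most a constant times
$$h_i(x)=\sum_\lambda e(\lambda x)(\kappa_i*g_\lambda)(x).$$
The terms with different $\lambda$ have disjoint spectra, and $\widehat\kappa_i\in[0,1]$ decreases with $i$. By Plancherel's theorem, for any $i_1<i_2<\cdots$,
$$\sum_x|h_{i_1}(x)|^2+\sum_l\sum_x|h_{i_{l+1}}(x)-h_{i_l}(x)|^2\le2\sum_{y,\lambda}|g_\lambda(y)|^2.$$
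Now use the Rademacher--Menshov argument: each $h_i-h_1$ is a sum of increments over dyadic blocks of indices, with at most one block of each of $O(\log m)$ lengths.
\end{proof}

Put $N_j=2^{2^j}$ and $W_j=\lfloor2^{j/4}\rfloor!$. For large $j$ and a power of two $N\in[N_{j+1},N_{j+2})$, let $\pi_N$ be the probability measure on $\Z$ proportional to $\rho_N1_{W_j\Z}$.

\begin{proposition}\label{P:key}
For large $j$, the function
$$\Err_j=\max_N\big(M_Nf-\pi_N\star M_{N_j}f\big)_+,$$
where $N$ runs over the powers of two in $[N_{j+1},N_{j+2})$, satisfies $\norm{\Err_j}_1\lesssim\exp(-j^c)$.
\end{proposition}
\begin{proof}
Set
$$L=N_j,\qquad W=W_j,\qquad\delta=4^{-j},\qquad\vartheta=\theta_\delta,\qquad D=\exp(2^{j/2}).$$
The letter $K$ denotes quantities $\qp(\delta)=\exp(j^{O(1)})$. Thus $K,W\le D^{o(1)}$ and $D\le L^{o(1)}$. There are $O(2^j)$ scales $N$, and all satisfy $N\ge L^2$. Call an error \emph{negligible} if its maximum over $N$ has $L^1$ norm $O(2^{-j/2})$. By Lemma~\ref{L:weight}, replacing $\theta$ by $\vartheta$ in $M_N$ and in $M_L$ causes a negligible error. By the same lemma, $M_N^\vartheta f$ and $M_L^\vartheta f$ are $O(j^3)$.

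{\bf First step: reduction to lists.} For each $N$, partition $\Z$ into intervals $I$ of length $N^d$. Take the lists $\cL_I$ from Corollary~\ref{C:single}(a), with a parameter $1/K\le\delta$ so small that $\vartheta$ is $K$-simple. Apply Lemma~\ref{L:circle}(b) with $q=2$ to each member of $\cL_I$, restricting $f$ to an $O(N^d)$-neighborhood of $I$. Since $K^CD^{-c}$ is much smaller than $\delta$, we have, up to a negligible error,
\begin{equation}\label{E:list}
M_N^\vartheta f(x)\le\max_{(R,\beta+\sigma)\in\cL_I}|(\rho_{N,\sigma}\tau_\beta)\star(e(R)f)(x)|\qquad(x\in I).
\end{equation}
Write $\tau_\beta=\tau_\beta'+\tau_\beta''$, where $\tau_\beta'$ consists of the terms with $W\lambda=0$ in $\T$.

{\bf Second step: the main term.} By orthogonality, $\tau_\beta'(m)$ is the mean value over $n$ of $\vartheta(n)e(\beta(n))W1_{Q(n)\equiv m\ (W)}$. On the other hand,
$$(W1_{W\Z}\rho_{N,\sigma})*\nu_{L,\beta}(m)=\frac1L\sum_n\omega(n/L)\vartheta(n)e(\beta(n))\,W1_{Q(n)\equiv m\ (W)}\,\rho_{N,\sigma}(m-Q(n)).$$
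Replace $\rho_{N,\sigma}(m-Q(n))$ by $\rho_{N,\sigma}(m)$ and sum by parts in $n$. This shows that the kernel differs from $\rho_{N,\sigma}\tau_\beta'$ by $O((KW)^C/L)$ in the norm $\norm\cdot_*$. The measure $W1_{W\Z}\rho_N$ has mass $1+O(W/N^d)$. Consequently,
$$|(\rho_{N,\sigma}\tau_\beta')\star(e(R)f)|\le\pi_N\star M_L^\vartheta f+O(L^{-1/2}).$$
It remains to bound the contribution of $\tau''_\beta$ to \eqref{E:list}.

{\bf Third step: a majorant.} For $y,z\in\Z$ define
$$\Psi_{R,\beta}(y,z)=\sum_u\rho_L(u-y)\,\tau_\beta''(u-z)\,e(R(u))f(u).$$
This is a trigonometric polynomial in $z$ with frequencies in $\cF_D$. We have $\norm{\rho_{N,\sigma}-\rho_{N,\sigma}*\rho_L}_*\lesssim K/L$ and $|\tau_\beta''|\le KD^2$. Hence
\begin{equation}\label{E:Psi}
|(\rho_{N,\sigma}\tau_\beta'')\star(e(R)f)(x)|\le\sum_y\rho_N(y-x)|\Psi_{R,\beta}(y,x)|+O(L^{-1/2}).
\end{equation}

Let $\mathcal B$ be the set of $\beta\in\mathcal V$, taken modulo $\Z[t]$, whose coefficients have a common denominator at most $K$. Then $|\mathcal B|\le K^C$. Regard $R$, modulo constants and $\Z[t]$, as a point of $\T^r$. Let $dR$ be Haar measure with total mass $\prod_{i=1}^rL^{di}$; for $r=0$ it is a unit point mass. This measure is invariant under $R\mapsto R(\cdot+y)$ for $y\in\Z$.

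Partition $\Z$ into intervals $J$ of length $L^d$. Let $\mathcal R_J$ be the set of all $R$ that occur in a list $\cL_I$, for some $N$ and some $I$ at scale $N$ within distance $CN^d$ of $J$. Then $|\mathcal R_J|\le K^C$.

Fix $y\in J$ and $z\in\Z$. Up to a factor of modulus one, $\Psi_{R,\beta}(y,z)$ is a trigonometric polynomial in the Taylor coefficients of $R$ at the left endpoint of $J$. Its degree in the $i$-th coefficient is $O(L^{di})$. It is therefore reproduced by a product $\mathcal K_J$ of de la Vall\'ee Poussin kernels, with $|\mathcal K_J|\lesssim1$ and $\int|\mathcal K_J|\,dR\lesssim1$. Put
$$\Omega_J(R)=\max_{R'\in\mathcal R_J}|\mathcal K_J(R'-R)|,\qquad\text{so that}\qquad\Omega_J\lesssim1,\quad\int\Omega_J\,dR\le K^C.$$
For an even integer $\ell=O(1)$ to be chosen below, define
$$\Theta(y,z)=\sum_{\beta\in\mathcal B}\int|\Psi_{R,\beta}(y,z)|^\ell\,\Omega_J(R)\,dR\qquad(y\in J).$$
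By H\"older's inequality, $|\Psi_{R,\beta}(y,z)|^\ell\lesssim\Theta(y,z)$ for all $R\in\mathcal R_J$, $\beta\in\mathcal B$, $y\in J$ and $z\in\Z$. So for every member of $\cL_I$ and every $x\in I$, the sum in \eqref{E:Psi} is at most a constant times
$$\Big(N^{-d}\sum_{|y-x|\le CN^d}\Theta(y,x)\Big)^{1/\ell}.$$
Since $\ell$ is even, $\Theta$ is a nonnegative trigonometric polynomial in $z$ with frequencies in $\cF_{D^\ell}$. Write $\E_z$ for its mean over a period. By Lemma~\ref{L:RM}, which costs a factor $O(j^2)$, the proposition will follow from
\begin{equation}\label{E:goal}
Z^{-1}\sum_y\E_z\Theta(y,z)^2\lesssim\exp(-j^c).
\end{equation}

{\bf Fourth step: restriction to the diagonal.} For $y\in J$, the function $\Theta(y,z)^2$ has $z$-frequencies in $\cF_{D^{2\ell}}$. Its coefficients are $O(D^C)$, and they change by $O(D^CL^{-d})$ when $y$ increases by $1$ within $J$. Summation by parts gives
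\begin{equation}\label{E:diag}
\E_{y\in J}\E_z\Theta(y,z)^2=\E_{y\in J}\Theta(y,y)^2+O(D^CL^{-d}).
\end{equation}
Only $O(Z/L^d)$ intervals $J$ contribute to \eqref{E:goal}.

Let $H=\lfloor L^{d-1/2}/W\rfloor$ and $E=E_{W,H}$. If $\lambda\in\cF_D$ and $W\lambda\ne0$, then $\norm{W\lambda}_\T\ge1/D$. Hence $\E_{u\in[H]}\tau_\beta(m-Wu)=\tau_\beta'(m)+O(D^C/H)$. Also $\rho_L$ varies by $O(L^{-d-1/2})$ over distances $WH$. It follows that
$$\Psi_{R,\beta}(y,y)=(\rho_L\tau_\beta'')\star(e(R)f)(y)=(1-E)\big((\rho_L\tau_\beta)\star(e(R)f)\big)(y)+O(L^{-1/4}).$$
Apply Lemma~\ref{L:circle}(b) with $q=2\ell$, restricting $f$ to an $O(L^d)$-neighborhood of $J$. For every $R$ and $\beta\in\mathcal B$ we get
$$\E_{y\in J}\big|\Psi_{R,\beta}(y,y)-(1-E)A_L^{(R,\beta)}f(y)\big|^{2\ell}\lesssim D^{-c}.$$
The total mass $|\mathcal B|\int\Omega_J\,dR$ is at most $K^C$, and $\Omega_J\lesssim1$. By the Cauchy--Schwarz inequality,
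\begin{equation}\label{E:Theta0}
\E_{y\in J}\Theta(y,y)^2\lesssim\E_{y\in J}\Theta_0(y)^2+K^CD^{-c},
\end{equation}
where
$$\Theta_0(y)=\sum_{\beta\in\mathcal B}\int|(1-E)A_L^{(R,\beta)}f(y)|^\ell\,dR.$$

{\bf Fifth step: large values.} Fix $y$ and $0<\eta<1$. We claim that the set of $(R,\beta)$ with $|A_L^{(R,\beta)}f(y)|\ge j^3\eta$ has measure $O(\eta^{-C_0})$, for some constant $C_0$ independent of $\ell$.

The sequence $\omega(n/L)\vartheta(n)f(y+Q(n))$ has mean square $O(j^6)$ on $[3L]$. Choose a maximal subfamily of our set whose phases $e(R(y+Q(n))+\beta(n))$ have pairwise correlations at most $c\eta^2$ on $[3L]$. By the usual Hal\'asz--Montgomery argument (Cauchy--Schwarz applied to a signed sum of these phases), it has $O(\eta^{-2})$ members.

Every $(R,\beta)$ in the set has correlation greater than $c\eta^2$ with some member $(R',\beta')$. By Weyl's theorem and \eqref{E:split}, $(R-R')(y+\cdot)$ is then $(O(\eta^{-C}),L^d)$-major and $\beta-\beta'$ is $(O(\eta^{-C}),L)$-major. The first condition confines $R$ to a set of measure $O(\eta^{-C})$. The second leaves $O(\eta^{-C})$ choices of $\beta$, because distinct fractions of denominator at most $K$ are separated by $K^{-2}\ge1/L$. This proves the claim.

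Choose $\ell>C_0+1$. Since $M_L^\vartheta f\lesssim j^3$, the claim gives
$$\sum_{\beta\in\mathcal B}\int|A_L^{(R,\beta)}f(y)|^{\ell-1}\,dR\lesssim j^C\qquad\text{for every }y.$$
By Minkowski's inequality the same holds with $(1-E)A_L^{(R,\beta)}f$ in place of $A_L^{(R,\beta)}f$. Therefore
$$\Theta_0(y)^2\lesssim j^C\sup_\chi|(1-E)A_L^\chi f(y)|.$$
Corollary~\ref{C:single}(b), with $w=\lfloor2^{j/4}\rfloor$, now gives $\norm{\Theta_0}_2^2\lesssim j^C\exp(-j^c)$. Together with \eqref{E:diag} and \eqref{E:Theta0}, this proves \eqref{E:goal} with a smaller $c$.
\end{proof}

\subsection{Conclusion}
We return to the system $(X,\mathcal X,\mu,T)$, and write $\kappa\star h=\sum_m\kappa(m)\,h\circ T^m$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Clearly (iii) implies (ii). Assume (ii), and let $g\in\cE_r(T^m)$. For a.e.\ $x$, on each residue class of $n$ modulo $m$ the sequence $g(T^{Q(n)}x)$ is a polynomial phase of degree at most $rd\le k$. As $k\ge1$, it follows that
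\begin{equation}\label{E:comb}
g(T^{Q(n)}x)\text{ is a finite linear combination of sequences }e(P(n)),\ P\in\R_k[t].
\end{equation}
Hence $\frac1N\sum_{n\le N}(f\bar g)(T^{Q(a_n)}x)\to0$ a.e. These averages are uniformly integrable and have integral $\int f\bar g\,d\mu$. So this integral vanishes, which gives (i).

Now assume (i). We verify the condition in Proposition~\ref{P:reduction}, with $|f|\le1$.

{\bf First step: convergence in the mean.} Fix $w>10$ and $H$, and let $W=w!$. For $\vartheta=\theta$ and $\chi=(R,V)$, on $\Z$ we have
$$|E_{W,H}A_N^\chi f|=|\nu_{N,V}\star E_{W,H}(e(R)f)|\le\nu_{N,0}\star U_{W,H}f.$$
Since $\norm{\nu_{N,0}}_*\lesssim1$, transferring Corollary~\ref{C:single}(b) to $X$ gives
$$\limsup_{N\to\infty}\norm{M_Nf}_1\lesssim\exp(-(\log w)^c)+\norm{U_{W,H}f}_1.$$
Let $H\to\infty$, using Lemma~\ref{L:linear}, and then let $w\to\infty$. As $M_Nf\lesssim1$, we obtain $\norm{M_Nf}_2\to0$.

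{\bf Second step: convergence almost everywhere.} Fix a large $j_0$. Let $j\ge j_0$, and let $N\in[N_{j+1},N_{j+2})$ be a power of two. For $j_0\le i\le j$ put
$$\kappa_{N,i}=\pi_N*\pi_{N_j}*\dots*\pi_{N_{i+1}},\qquad\text{so that }\kappa_{N,j}=\pi_N.$$
Iterating the definition of $\Err_i$ gives
\begin{equation}\label{E:chain}
M_Nf\le\Err_j+\sum_{i=j_0}^{j-1}\kappa_{N,i+1}\star\Err_i+\kappa_{N,j_0}\star M_{N_{j_0}}f.
\end{equation}
The measure $\pi_N$ lives on $W_j\Z$ and is $O(W_jN^{-d})$. The measure $\pi_{N_i}$ lives on $W_{i-1}\Z$. Since $\rho_{N_i}'=O(N_i^{-2d})$, it gives mass at most $(1+2^{-i})W_{i-1}/W_i$ to each residue class modulo $W_i$. By downward induction on $i$, the measure $\kappa_{N,i}$ is supported on $W_i\Z\cap[0,CN^d]$ and is $O(W_iN^{-d})$, uniformly in $i$ and $N$.

Thus $\sup_N\kappa_{N,i}\star|h|$ is dominated by a constant times the ergodic maximal function of $h$ for $T^{W_i}$, and so has $L^2$ norm $O(\norm h_2)$. The functions $\Err_i$ are uniformly bounded, so Proposition~\ref{P:key} gives $\norm{\Err_i}_2\lesssim\exp(-i^c)$. By \eqref{E:chain},
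$$\Big\lVert\sup_{N=2^m\ge N_{j_0+1}}M_Nf\Big\rVert_2\lesssim\norm{M_{N_{j_0}}f}_2+\sum_{i\ge j_0}\exp(-i^c).$$
By the first step, the right side tends to $0$ as $j_0\to\infty$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:conv}]
By countability we may fix $Q$ and a bound $k$ for the degree of $P$. We may assume that $p<\infty$, and that $Q$ is nonconstant, the constant case being the classical equidistribution theorem quoted below. By \eqref{E:max} we may take $\phi=e$. The exceptional set is the projection of a Borel subset of $X\times\R_k[t]$, so it is universally measurable. By the ergodic decomposition we may therefore assume that $T$ is ergodic.

By \eqref{E:max}, the functions for which the conclusion holds form a closed subspace of $L^p(\mu)$. By Theorem~\ref{T:main}, this subspace contains every $f$ with $\E(f|\mathcal A)=0$, where $\mathcal A$ is the factor generated by $\cQ_r(T)$. It also contains $\cQ_r(T)$. This follows from \eqref{E:comb}, because $\frac1N\sum_{n\le N}e(P(a_n))$ converges for every real polynomial $P$: use Weyl's theorem for the integers, and Rhin's theorem~\cite{Rh} together with the prime number theorem in progressions for the primes. Hence the subspace is all of $L^p(\mu)$.
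\end{proof}

\section{Two examples}
The first example illustrates the level $\lfloor k/d\rfloor$. Let $T(x,y)=(x+\alpha,y+x)$ on $\T^2$, with $\alpha$ irrational, and let $f(x,y)=e(y)$. Then $f\in\cE_2(T)$, while $\cQ_1(T)$ consists of functions of $x$ alone. So for $Q(t)=t^2$ the averages \eqref{E:avg} tend to $0$ a.e., uniformly over all cubic polynomials $P$. At every point, however, there is a quartic $P$ with $e(P(n))f(T^{n^2}(x,y))=1$ for all $n$.

The second example shows that the powers of $T$ are needed in condition (i). Frantzikinakis \cite[Section 3]{F} constructed an ergodic system and a function $f\in\cE_2(T^2)$ that is orthogonal to $\cE_r(T)$ for every $r$. This $f$ is not orthogonal to $\cQ_r(T)$ when $r\ge2$. By Theorem~\ref{T:main}, conclusion (ii) fails for it along every $Q$ of degree $d$, for the integers and for the primes, as soon as $k\ge2d$.

\begin{thebibliography}{99}
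\small
\bibitem{BJT} L. Becker, A. Jamneshan, C. Thiele. Quantitative polynomial Wiener-Wintner theorems. arXiv:2601.03999.
\bibitem{Bo} J. Bourgain. Pointwise ergodic theorems for arithmetic sets. \emph{Publ. Math. IH\'ES} 69 (1989).
\bibitem{BK} F. Brokering Pinilla, B. Krause. Gowers uniformity and pointwise (non-)convergence of weighted ergodic averages. arXiv:2611.41380.
\bibitem{BM} Z. Buczolich, R. D. Mauldin. Divergent square averages. \emph{Ann. of Math.} 171 (2010).
\bibitem{EK} T. Eisner, B. Krause. (Uniform) convergence of twisted ergodic averages. \emph{Ergodic Theory Dynam. Systems} 36 (2016).
\bibitem{EZ} T. Eisner, P. Zorin-Kranich. Uniformity in the Wiener-Wintner theorem for nilsequences. \emph{Discrete Contin. Dyn. Syst.} 33 (2013).
\bibitem{FFK} J. Fornal, A. Fragkos, B. Krause, M. Lacey, H. Mousavi, Y.-C. Sun. The Wiener Wintner theorem along the primes. arXiv:2601.10459.
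\bibitem{F} N. Frantzikinakis. Uniformity in the polynomial Wiener-Wintner theorem. \emph{Ergodic Theory Dynam. Systems} 26 (2006).
\bibitem{FHK} N. Frantzikinakis, B. Host, B. Kra. The polynomial multidimensional Szemer\'edi theorem along shifted primes. \emph{Israel J. Math.} 194 (2013).
\bibitem{GT} B. Green, T. Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} 175 (2012).
\bibitem{HK1} B. Host, B. Kra. Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} 161 (2005).
\bibitem{HK2} B. Host, B. Kra. Uniformity seminorms on $\ell^\infty$ and applications. \emph{J. Anal. Math.} 108 (2009).
\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright. The multilinear circle method and a question of Bergelson. arXiv:2411.09478.
\bibitem{KMSZ} D. Kosz, M. Mirek, W. S{\l}omian, J. Zhang. Remarks on the Ionescu--Wainger multiplier theorem. arXiv:2606.12663.
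\bibitem{KMTT} B. Krause, H. Mousavi, T. Tao, J. Ter\"av\"ainen. Pointwise convergence of bilinear polynomial averages over the primes. arXiv:2409.10510.
\bibitem{KKL1} N. Kravitz, B. Kuca, J. Leng. Quantitative concatenation for polynomial box norms. arXiv:2407.08636.
\bibitem{KKL2} N. Kravitz, B. Kuca, J. Leng. Corners with polynomial side length. arXiv:2407.08637.
\bibitem{LaV} P. LaVictoire. Universally $L^1$-bad arithmetic sequences. \emph{J. Anal. Math.} 113 (2011).
\bibitem{Le} J. Leng. Efficient equidistribution of nilsequences. arXiv:2312.10772.
\bibitem{LSS} J. Leng, A. Sah, M. Sawhney. Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm. arXiv:2402.17995.
\bibitem{L} E. Lesigne. Spectre quasi-discret et th\'eor\`eme ergodique de Wiener-Wintner pour les polyn\^omes. \emph{Ergodic Theory Dynam. Systems} 13 (1993).
\bibitem{MS} N. Mehlhop, W. S{\l}omian. Oscillation and jump inequalities for the polynomial ergodic averages along multi-dimensional subsets of primes. arXiv:2212.09874.
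\bibitem{Na} R. Nair. On polynomials in primes and J. Bourgain's circle method approach to ergodic theorems II. \emph{Studia Math.} 105 (1993).
\bibitem{PP} S. Peluse, S. Prendiville. Quantitative bounds in the nonlinear Roth theorem. \emph{Invent. Math.} 238 (2024).
\bibitem{Rh} G. Rhin. Sur la r\'epartition modulo $1$ des suites $f(p)$. \emph{Acta Arith.} 23 (1973).
\bibitem{TT} T. Tao, J. Ter\"av\"ainen. Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions. arXiv:2107.02158.
\bibitem{Tr} B. Trojan. Variational estimates for discrete operators modeled on multi-dimensional polynomial subsets of primes. \emph{Math. Ann.} 374 (2019).
\bibitem{WW} N. Wiener, A. Wintner. Harmonic analysis and ergodic theory. \emph{Amer. J. Math.} 63 (1941).
\bibitem{Wi} M. Wierdl. Pointwise ergodic theorem along the prime numbers. \emph{Israel J. Math.} 64 (1988).
\end{thebibliography}
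\end{document}
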